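\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}\def\PP{\mathbb P}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bc{\mathbf c}\def\bk{\mathbf k}
\def\br{\mathbf r}\def\bt{\mathbf t}\def\bu{\mathbf u}\def\bv{\mathbf v}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bM{\mathbf M}\def\one{\mathbf 1}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}\def\cX{\mathcal X}
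\def\cZ{\mathcal Z}\def\fS{\mathfrak S}\def\fJ{\mathfrak J}
\def\Vp{\mathbb V^{\mathrm{ploc}}}
\def\dd{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Prime points on random Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge d\ge 2$. Among the forms of degree $d$ in $n+1$ variables and of height at most $A$ that have no local obstruction to solubility in the primes, we show that the proportion without a prime zero is $O(A^{-\delta})$, where $\delta>0$ is absolute. Holdridge had saved a power of $\log\log A$, with cubic surfaces and plane conics left out. We also show that the least prime zero almost always has size $A^{1/(n+1-d)+o(1)}$. The main inputs are a weight on the primes that is exactly equidistributed to all moduli up to a small power of the length, and a count of $2\times3$ matrices with prime minors.
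\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix integers $n\ge d\ge2$ and put $N=\binom{n+d}{d}$. Let $\nu:\R^{n+1}\to\R^N$ list the monomials of degree $d$, so that $f_\ba(\bx)=\langle\ba,\nu(\bx)\rangle$ is the form with coefficient vector $\ba$. Write $\cP$ for the set of primes. By a \emph{prime vector} we mean an element of $\cP^{n+1}$ whose coordinates are not all equal; such a vector is primitive. A \emph{prime zero} of $f_\ba$ is a prime vector at which $f_\ba$ vanishes. We call $\ba\in\Z^N$ \emph{locally soluble} if $f_\ba$ has a zero in $(\R^+)^{n+1}$ and, for every prime $p$, a zero in $(\Z_p^\times)^{n+1}$.

A hypersurface $V\subset\PP^n$ of degree $d$ over $\mathbb Q$ has a primitive coefficient vector $\pm\ba_V$. In the notation of Holdridge \cite{H2}, $V(\cP)$ is the set of prime zeros of $f_{\ba_V}$, and $\Vp_{d,n}(A)$ is the set of $V$ for which $\ba_V$ is locally soluble and has Euclidean norm at most $A$. Holdridge proved \cite[Theorem 1.1]{H2} that
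\begin{equation}\label{density}
\#\Vp_{d,n}(A)\gg A^N\qquad\text{if }(d,n)\ne(2,2).
\end{equation}
The main result of that paper, \cite[Theorem 1.2]{H2}, is that if $(d,n)\notin\{(2,2),(3,3)\}$, then the proportion of $V\in\Vp_{d,n}(A)$ with $V(\cP)=\emptyset$ is $O((\log\log A)^{-\kappa})$ for each $\kappa<(n-2)/(9n+2)$.

We extend this to the whole Fano range, and we save a power of $A$.

\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for all $n\ge d\ge2$,
\[\frac{1}{\#\Vp_{d,n}(A)}\#\left\{V\in\Vp_{d,n}(A):V(\cP)=\emptyset\right\}\ll_{d,n}A^{-\delta}.\]
\end{thm}

The proof also locates the least prime point. Let $\mathfrak m(V)$ be the smallest norm of an element of $V(\cP)$, with $\mathfrak m(V)=\infty$ if there is none.

\begin{thm}\label{least}
Let $n\ge d\ge2$ and $\eta>0$. There is $\delta'=\delta'(d,n,\eta)>0$ such that
\[A^{1/(n+1-d)-\eta}\le\mathfrak m(V)\le A^{1/(n+1-d)+\eta}\]
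for all but a proportion $O(A^{-\delta'})$ of the $V\in\Vp_{d,n}(A)$.
\end{thm}

Both theorems are unconditional. The implied constants are ineffective, since we use Siegel's theorem.

The corresponding question for rational points was settled by Browning, Le Boudec and Sawin \cite{BBS} in every case but that of cubic surfaces, which Browning and Zanoli \cite{BZ} have recently supplied. These papers save a power of $\log A$. Diagonal equations had been treated earlier by Br\"udern and Dietmann \cite{BD}, and their prime solutions were studied by Holdridge \cite{H1}. For conics the Hasse--Minkowski theorem disposes of rational points but says nothing about prime points. Moreover the locally soluble conics have density zero, so in this case Theorem \ref{main} is a statement about a sparse family.

Results for individual equations, which go back to Cook and Magyar \cite{CM} for general forms, need many more variables. Diao and Yamagishi \cite{DY} treat every smooth hypersurface of degree $d\ge4$ in at least $24d^42^d$ variables, and Green \cite{G1} treats generic quadratic forms in $8$ variables. In such ranges the exceptions lie on a proper subvariety, so that a power saving is already known.

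\begin{remark}
We have not determined the best exponent, and our $\delta$ is very small. However, no saving beyond a power is possible. The forms with $\nabla f(1,\dots,1)=\mathbf 0$ make up a rational subspace of dimension $N-n-1$, and the integral ones are locally soluble. By Taylor's theorem, those in a narrow cone about $(x_0+\dots+x_n)^{d-2}\sum_i(x_i-x_0)^2$ have no positive real zero off the diagonal. So the proportion in Theorem \ref{main} is $\gg A^{-n-1}$.
\end{remark}

The cases $n\ge3$ and $n=2$ require different methods. They are the subject of the next three theorems.

\begin{thm}\label{higher}
There is an absolute constant $c>0$ with the following property. Let $n\ge\max\{d,3\}$ and $\eta>0$, and let $X$ be a positive integer with $X\le A^{2n/5}$ and $X^{n+1-d}\ge A^{1+\eta}$. Then the number of locally soluble $\ba$ with $\|\ba\|\le A$ for which $f_\ba$ has no prime zero in $[1,X]^{n+1}$ is
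\[\ll A^N\min\left\{X,X^{n+1-d}/A\right\}^{-c/n}.\]
\end{thm}

\begin{thm}\label{conics}
Let $d=n=2$. For each $\eta>0$ there is $\delta>0$ such that, for all but $O(A^{6-\delta})$ of the locally soluble $\ba$ with $\|\ba\|\le A$, the form $f_\ba$ has a prime zero of norm at most $A^{1+\eta}$.
\end{thm}

\begin{thm}\label{conicdensity}
We have $\#\Vp_{2,2}(A)\gg A^{6-\eps}$ for every $\eps>0$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{least} assuming Theorems \ref{higher}, \ref{conics} and \ref{conicdensity}]
Let $n\ge3$. In Theorem \ref{higher} take $X=\lfloor A^{2n/5}\rfloor$. The minimum there is at least $X/A\gg A^{n/15}$, so by \eqref{density} the exceptional proportion is $O(A^{-c/15})$. For the upper bound in Theorem \ref{least} we may assume $\eta\le1/5$, and we take $X=\lfloor A^{1/(n+1-d)+\eta/2}\rfloor$ instead. When $n=2$, both conclusions follow from Theorems \ref{conics} and \ref{conicdensity}. Finally, Lemma \ref{smallzeros} below shows that the lower bound in Theorem \ref{least} fails for only $O(A^{N-\eta})$ hypersurfaces.
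\end{proof}

\section*{Outline of the proof}
A power saving requires primes of size $X$ in progressions to moduli as large as a power of $X$, where zeros of $L$-functions could distort their distribution. In Section \ref{secweight} we cancel the distortion by reweighting the primes. The weight solves a linear system, which is invertible by the theorem of Gallagher that Montgomery and Vaughan \cite{MV} used for the exceptional set in Goldbach's problem. A correction with a similar purpose is the damping term of Green \cite{G2}.

Section \ref{seclattice} contains the geometry of numbers that we need, and the proof of Theorem \ref{conicdensity}. Here we borrow from Zanoli \cite{Z} and Browning and Zanoli \cite{BZ} the device of counting only ``good'' points. Section \ref{secseries} gives a lower bound for truncated singular series that does not require absolute convergence.

In Section \ref{sechigher} we prove Theorem \ref{higher}. As in \cite{BBS,H2}, we compare a counting function with a product of local factors in mean square, and then show that these factors are seldom small. We make the comparison by the circle method, in the spirit of \cite{BD}.

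For conics that comparison fails. In Section \ref{secconic} we use instead the classical fact that a soluble conic is the determinant of a $2\times2$ matrix of linear forms. Its points are then the vectors of minors of the members of a pencil of $2\times3$ matrices. We show that matrices with prime minors, suitably weighted, are equidistributed, and deduce that almost every admissible pencil contains one. The deduction rests on the near independence of two members of a random pencil, as in the work on Schinzel's hypothesis on average in \cite{SS,BST}.

\section*{Notation}
The letter $p$ denotes a prime, and $\eps$ is an arbitrarily small positive number that may change from line to line. Implied constants may depend on $d,n,\eps,\eta$, while $c_0,\dots,c_4$ are absolute. The parameters $A,X,Y,T$ are always large. We write $e(t)=e^{2\pi it}$, and $\mathfrak c_q(m)$ is Ramanujan's sum. The norm $\|\cdot\|$ is Euclidean, $\bx\wedge\by$ is the vector of $2\times2$ minors of $\bx$ and $\by$, and $\cG(\bx,\by)$ is the gcd of these minors. The lattice of integer vectors orthogonal to $\bx$ is $\Lambda_\bx$.

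We often use the standard fact that a lattice $\Lambda$ of rank $r$ which contains $r$ independent vectors of norm $O(B)$ satisfies
\begin{equation}\label{latticecount}
\#\{\bv\in\Lambda:\|\bv\|\le B\}\ll B^r/\det\Lambda.
\end{equation}

\section{An Equidistributed Weight on the Primes}\label{secweight}
We begin with Gallagher's prime number theorem \cite[Theorem 7]{Ga}, in the form given in \cite[Lemmas 4.1 and 4.3]{MV}.

\begin{lemma}\label{gallagher}
There are $c_1,c_2,c_3>0$ such that the following holds whenever $\exp(\sqrt{\log X})\le P\le X^{c_2}$. There is at most one primitive character $\tilde\chi$ of conductor at most $P$ whose $L$-function has a real zero $\tilde\beta\ge1-c_1/\log P$. If it exists, it is quadratic and $\tilde\beta$ is unique. Put $\Theta=(1-\tilde\beta)\log P$ in that case, and $\Theta=1$ otherwise. Then for each interval $I=(u,v]\subset(0,X]$ with integer endpoints and $|I|\ge X/P$,
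\[\sum_\chi\Big|\sum_{p\in I}\chi(p)\log p-\one_{\chi=1}|I|+\one_{\chi=\tilde\chi}\sum_{m\in I}m^{\tilde\beta-1}\Big|\ll\Theta|I|\exp\Big(-c_3\frac{\log X}{\log P}\Big).\]
Here $\chi$ runs over the primitive characters of conductor at most $P$, and the implied constant is absolute.
\end{lemma}

When $P$ is a power of $X$ this saves only a constant factor, but that is enough for the construction below.

\begin{lemma}\label{weight}
There is $c_0\in(0,1/100)$ with the following property. Let $X$ be a large integer, let $R=X^{c_0}$, and let $\cI$ be a partition of $(0,X]$ into intervals $(u,v]$ with integer endpoints and lengths between $X/R$ and $3X/R$. Then there is $w:\Z\to[0,\infty)$, supported on the primes in $(R,X]$ and satisfying $w\ll X^\eps$, such that
\begin{equation}\label{exact}
\sum_{\substack{m\in I\\ m\equiv r\ (\mathrm{mod}\ q)}}w(m)=\frac{|I|}{\varphi(q)}\qquad(I\in\cI,\ q\le R,\ \gcd(r,q)=1).
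\end{equation}
\end{lemma}
\begin{proof}
We construct $w$ on each $I\in\cI$ separately. Apply Lemma \ref{gallagher} with $P=R^4$, taking $4c_0\le c_2$. We use only primes $p>P$, so we may identify a product of characters with the primitive character inducing it.

If $\tilde\chi$ exists and has conductor at most $R^2$, let $\cX$ consist of the primitive characters of conductor at most $R$ and their products with $\tilde\chi$, and put $\kappa=|I|^{-1}\sum_{m\in I}m^{\tilde\beta-1}$. At least half of the integers in $I$ exceed $P$, and $\Theta\le c_1$, so $1-\kappa\ge\frac12(1-e^{-\Theta})\gg\Theta$. Otherwise, let $\cX$ consist of the primitive characters of conductor at most $R$, put $\kappa=0$, and omit the terms below that involve $\tilde\chi$. In both cases $\Theta\ll1-\kappa$, and Siegel's theorem gives $1-\kappa\gg X^{-\eps}$.

Consider the matrix
\[G_{\chi,\psi}=\frac1{|I|}\sum_{p\in I,\ p>P}\psi(p)\overline{\chi}(p)\log p\qquad(\chi,\psi\in\cX).\]
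Write $G=D+E$, where $(D\bb)_\chi=b_\chi-\kappa b_{\chi\tilde\chi}$. For fixed $\psi$, the characters $\psi\overline\chi$ are distinct. Their conductors are at most $R^4$ in the first case and at most $R^2$ in the second. Hence Lemma \ref{gallagher} bounds the column sums of $E$, and its operator norm on $\ell^1(\cX)$ satisfies
\[\|E\|_1\ll(1-\kappa)e^{-c_3/(4c_0)}+P^3R/X.\]
The last term accounts for the primes $p\le P$. We fix $c_0$ so small that $\|E\|_1\le(1-\kappa)/3$ for large $X$. Since $\|D^{-1}\|_1\le(1-\kappa)^{-1}$, we have $\|ED^{-1}\|_1\le1/3$.

Let $\mathbf e$ be the indicator of the trivial character, and put $\bb'=(1+ED^{-1})^{-1}\mathbf e$ and $\bb=D^{-1}\bb'$. Then $G\bb=\mathbf e$ and $\|\bb'-\mathbf e\|_1\le1/2$. For $p\in I$ with $p>P$ let $F(p)=\sum_\psi b_\psi\psi(p)$. We have
\[(1-\kappa\tilde\chi(p))F(p)=\sum_\psi b'_\psi\psi(p),\]
and the right side is within $1/2$ of $1$. Hence $0<\operatorname{Re}F(p)\ll X^\eps$. The equation $G\bb=\mathbf e$ shows that $\sum_pF(p)\overline\chi(p)\log p=\one_{\chi=1}|I|$ for every primitive $\chi$ of conductor at most $R$. By orthogonality, $F(p)\log p$ satisfies \eqref{exact}. So does its real part, which we take as $w(p)$.
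\end{proof}

\section{Lattices of Forms through One or Two Points}\label{seclattice}
Let $\cD=\{\bt\in(0,1]^{n+1}:t_0+\dots+t_n\ge1/2\}$, and let $\cZ(X)$ be the set of primitive integer vectors in $X\cD$. These have norm $\asymp X$, and any two are linearly independent. We call $\bx\in\cZ(X)$ \emph{good} if $\Lambda_\bx$ contains $n$ independent vectors of norm at most $A^{1/2}/2$.

We use Schmidt's theorem \cite{Sch} that $\Z^{n+1}$ has $O(h^{n+1})$ primitive sublattices of rank $2$ and determinant at most $h$. For cubic surfaces the next lemma is essentially in \cite[Section 2]{BZ}, and the same argument works in general.

\begin{lemma}\label{good}
All but $O(X^{n+2}A^{-n/2})$ elements of $\cZ(X)$ are good. If $\bx\ne\by$ are good, then each of the spaces $\nu(\bx)^\perp$ and $\nu(\bx)^\perp\cap\nu(\by)^\perp$ is spanned by integer vectors of norm at most $A$.
\end{lemma}
\begin{proof}
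The dual of $\Lambda_\bx$ is the orthogonal projection of $\Z^{n+1}$ to $\bx^\perp$. If $\bx$ is not good, Mahler's transference theorem gives a nonzero vector of norm $O(A^{-1/2})$ in this dual. So $\bx$ lies in a primitive lattice of rank $2$ and determinant $h\ll XA^{-1/2}$. By \eqref{latticecount} such a lattice contains $O(1+X^2/h)=O(X^2/h)$ elements of $\cZ(X)$. Summing over dyadic $h$ proves the first claim.

For the second, consider the products $\ell\ell'm$, where $\ell\in\Lambda_\bx$ and $\ell'\in\Lambda_\by$ are linear forms of norm at most $A^{1/2}/2$ and $m$ is a monomial of degree $d-2$. They have norm at most $A$. Their span is the degree $d$ part of the product of the ideals of the two points. In real coordinates in which $\bx,\by$ are the first two basis vectors, this product is $(t_1,t_2,\dots,t_n)(t_0,t_2,\dots,t_n)$. It contains every monomial of degree $d$ except $t_0^d$ and $t_1^d$, as required. For a single point, use the products of $\ell$ with monomials of degree $d-1$.
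\end{proof}

For distinct $\bx,\by\in\cZ(X)$ put
\[\tau(\bx,\by)=X^2\cG(\bx,\by)/\|\bx\wedge\by\|.\]
Thus $X^2/\tau(\bx,\by)$ is the determinant of the primitive lattice of rank $2$ containing $\bx$ and $\by$, and $1\ll\tau\le X^2$. The following estimates are simple versions of ones in \cite[Sections 3 and 4]{BBS}.

\begin{lemma}\label{pairs}
The integer $g=\cG(\nu(\bx),\nu(\by))$ satisfies
\[g\ll\tau(\bx,\by),\qquad\frac{g}{\|\nu(\bx)\wedge\nu(\by)\|}\ll\frac{\tau(\bx,\by)}{X^{2d}}.\]
The number of pairs with $t<\tau(\bx,\by)\le2t$ is $O(X^{2n+2}t^{1-n})$.
\end{lemma}
\begin{proof}
Suppose that $p^k\mid g$ with $k\ge1$, and choose $i$ with $p\nmid x_i$. Then $\nu(\by)$ is congruent modulo $p^k$ to a unit multiple of $\nu(\bx)$. Comparing the monomials $t_i^d$ and $t_i^{d-1}t_j$ gives $y_j/y_i\equiv x_j/x_i$. Hence $g\le\cG(\bx,\by)\ll\tau$. Next, there is a fixed linear map sending $\nu(\bt)$ to $(t_0+\dots+t_n)^{d-1}\bt$, and therefore $\|\nu(\bx)\wedge\nu(\by)\|\gg X^{2d-2}\|\bx\wedge\by\|$. This gives the second bound. Finally, with $h=X^2/t$, Schmidt's theorem and \eqref{latticecount} bound the number of pairs by $O(h^{n+1}(X^2/h)^2)$.
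\end{proof}

The next lemma is a case of the first moment bound of Le Boudec \cite{LB}.

\begin{lemma}\label{smallzeros}
If $B\le A$, there are $O(A^{N-1}B^{n+1-d})$ vectors $\ba\in\Z^N$ with $\|\ba\|\le A$ for which $f_\ba$ has a nonzero integer zero of norm at most $B$.
\end{lemma}
\begin{proof}
For primitive $\bx$, the lattice $\Lambda_{\nu(\bx)}$ has determinant $\asymp\|\bx\|^d$. The products of the forms $x_jt_i-x_it_j$ with monomials span it over $\R$ and have norm at most $\|\bx\|$. Now apply \eqref{latticecount} and sum over $\bx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conicdensity}]
Let $d=n=2$, $0<\eta<1/10$ and $X=A^{1-\eta}$. By Lemma \ref{good} there are $\gg X^3/(\log X)^3$ good prime vectors in $(X/2,X]^3$. Let $r(\ba)$ be the number of these at which $f_\ba$ vanishes. By van der Corput's form of Minkowski's theorem, each $\Lambda_{\nu(\bx)}$ has $\gg A^5/X^2$ points of norm at most $A$. Thus
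\[\sum_{\|\ba\|\le A}r(\ba)\gg A^5X/(\log X)^3.\]
The determinant of $\Lambda_{\nu(\bx)}\cap\Lambda_{\nu(\by)}$ is $\|\nu(\bx)\wedge\nu(\by)\|/g$. So \eqref{latticecount} and Lemmas \ref{good} and \ref{pairs} give
\[\sum_{\|\ba\|\le A}r(\ba)^2\ll A^5X+\frac{A^4}{X^4}\sum_{\bx\ne\by}\tau(\bx,\by)\ll A^5X+A^4X^2\log X\ll A^5X.\]
By Cauchy's inequality, $r(\ba)>0$ for $\gg A^{6-\eta}/(\log A)^6$ vectors $\ba$.

We discard the $O(A^{6-5\eta})$ vectors that are divisible by an integer exceeding $A^\eta$. We also discard those for which, for some $p\in(X/2,X]$, the conic $f_\ba=0$ over $\F_p$ has a singular $\F_p$-point on a coordinate line. For each $p$ this excludes $O(p^4)$ residue classes, so $O(A^6/X)$ vectors are lost in all.

We claim that each remaining $\ba$ is locally soluble. Its prime zero $\bx$ serves at every place other than $x_0,x_1,x_2$. If $p=x_i$, then $\bx$ reduces to a point on a coordinate line, which must be a smooth point. So the reduced conic is either smooth, or a pair of distinct $\F_p$-lines meeting off the coordinate lines. As $p$ is large, in both cases there is a smooth $\F_p$-point with nonzero coordinates, and Hensel's lemma proves the claim. Each $V$ arises from at most $2A^\eta$ of these vectors, so $\#\Vp_{2,2}(A)\gg A^{6-3\eta}$.
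\end{proof}

\section{Bounding a Truncated Singular Series from Below}\label{secseries}
In this section $N$ may be any positive integer. Fix a Schwartz function $\Omega\ge0$ on $\R^N$ with $\Omega\ge1$ on $[-1,1]^N$, whose Fourier transform is supported in the open unit ball. Poisson summation gives
\begin{equation}\label{poisson}
\sum_{\ba\in\Z^N}\Omega(\ba/A)e(\langle\ba,\bv\rangle)\ll A^N\one_{\dist(\bv,\Z^N)<1/A}\qquad(\bv\in\R^N).
\end{equation}

\begin{defn}
Let $\gamma\ge1$. A family $(s_q)_{q\ge1}$ of real functions on $\Z^N$ has \emph{type $\gamma$} if
\begin{itemize}
\item $s_q(\ba)$ is a multiplicative function of $q$ for each $\ba$;
\item $s_q$ is a linear combination of the functions $e(\langle\ba,\bb\rangle/q)$ with $\gcd(q,\bb)=1$;
\item the mean of $s_q^2$ over $(\Z/q\Z)^N$ is $O(q^{-1-\gamma+\eps})$.
\end{itemize}
\end{defn}

Distinct frequencies $\bb/q$ with $q\le A^{1/2}$ are at least $1/A$ apart modulo $\Z^N$. So \eqref{poisson} shows that, for any set $\mathcal Q$ of integers in $[1,A^{1/2}]$,
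\begin{equation}\label{orth}
\sum_{\ba\in\Z^N\cap[-A,A]^N}\Big(\sum_{q\in\mathcal Q}s_q(\ba)\Big)^2\ll A^N\sum_{q\in\mathcal Q}q^{-1-\gamma+\eps}.
\end{equation}
Given a large number $z$, we put $Q=z^5$ and
\begin{equation}\label{Sdef}
\fS(\ba)=\sum_{q\le Q}s_q(\ba),\qquad\sigma_p(\ba)=\sum_{k\ge0,\ p^k\le Q}s_{p^k}(\ba).
\end{equation}

\begin{lemma}\label{series}
Let $(s_q)$ have type $\gamma$ and suppose that $Q^4\le A$. For all but $O(A^Nz^{-1/3})$ integer vectors $\ba\in[-A,A]^N$, the following holds. If $\sigma_p(\ba)>0$ for all $p\le z$ and
\begin{equation}\label{tame}
\prod_{p\le z}\max\{\sigma_p(\ba),\sigma_p(\ba)^{-1}\}\le z^{\gamma/5},
\end{equation}
then $\fS(\ba)\ge\frac12z^{-\gamma/5}$.
\end{lemma}
\begin{proof}
Let $\fS_y$ be the sum of $s_q$ over those $q\le Q$ with no prime factor exceeding $y$. For $p\le z$ put $D_p=\sigma_p\fS_{p-1}-\fS_p$. By multiplicativity, $D_p$ is the sum of $s_q$ over some set of integers in $(Q,Q^2]$. Likewise $\fS-\fS_z$ is the sum over some set in $(z,Q]$. By \eqref{orth} and Chebyshev's inequality, we have
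\[|\fS-\fS_z|\le z^{-\gamma/4}\quad\text{and}\quad|D_p|\le z^{-1-\gamma/2}\text{ for all }p\le z,\]
apart from $\ll A^Nz^\eps(z^{-\gamma/2}+z^{3+\gamma}Q^{-\gamma})\ll A^Nz^{-1/3}$ vectors. Since $\fS_1=1$, induction gives
\[\fS_z=\prod_{p\le z}\sigma_p-\sum_{p\le z}D_p\prod_{p<p'\le z}\sigma_{p'}.\]
Together with \eqref{tame}, this yields $\fS\ge z^{-\gamma/5}-z^{-3\gamma/10}-z^{-\gamma/4}$.
\end{proof}

\section{Hypersurfaces of Dimension at Least Two}\label{sechigher}
In this section we prove Theorem \ref{higher}. Let $R,\cI,w$ be as in Lemma \ref{weight}, and put
\[\cM=\frac{X^{n+1-d}}A,\quad Q=\min\{X,\cM\}^{c_0/(4n)},\quad Z=Q^n,\quad z=Q^{1/5},\quad L=z^{1/1000}.\]
All of these exceed a fixed power of $A$. Also $Z^4\le\min\{R,\cM\}$ and $Q^4\le A$. We will show that the number of exceptions is $O(A^N/L)$, which gives the theorem with $c=c_0/20000$.

Let $\Xi$ be the set of good prime vectors in $X\cD$, let $w(\bx)=w(x_0)\cdots w(x_n)$, and define
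\[\cN(\ba)=\sum_{\bx\in\Xi,\ f_\ba(\bx)=0}w(\bx).\]
The Archimedean factor is
\[\fJ(\ba)=Z\int_\cD K\Big(\frac{Zf_\ba(\bt)}A\Big)\dd\bt,\qquad\text{where }K(t)=\Big(\frac{\sin\pi t}{\pi t}\Big)^2.\]
The non-Archimedean factor $\fS(\ba)$ is given by \eqref{Sdef}, with
\[s_q(\ba)=\frac1{\varphi(q)^{n+1}}\sum_{\br\in((\Z/q\Z)^\times)^{n+1}}\mathfrak c_q(f_\ba(\br)).\]
This is multiplicative in $q$, and its frequencies $b\nu(\br)/q$, with $b$ a unit, have exact order $q$. If $b\nu(\br)\equiv b'\nu(\br')$, then $\br'$ is a unit multiple of $\br$, and $b'$ is determined by $b,\br,\br'$. The mean of $s_q^2$ is therefore $\varphi(q)^{1-n}$, and the family has type $n-2$.

\subsection{The variance}
\begin{lemma}\label{variance}
We have
\[\sum_{\|\ba\|\le A}\big(\cN(\ba)-\cM\fS(\ba)\fJ(\ba)\big)^2\ll A^{N+\eps}\cM^2Q^{2-n}.\]
\end{lemma}
\begin{proof}
Let $H=AX^d/Z$ and
\[\rho(\theta)=1-\sum_\alpha\max\{0,1-H|\theta-\alpha|\},\]
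where $\alpha$ runs over the rationals with denominator at most $Q$. The summands have disjoint supports. Hence $0\le\rho\le1$, and $\rho(\theta)\le H|\theta-\alpha|$ for each such $\alpha$. We have $\cN=\cN^\sharp+\cN^\flat$, where
\begin{align*}
\cN^\sharp(\ba)&=\frac1H\sum_{q\le Q}\sum_{\bx\in\Xi}w(\bx)\mathfrak c_q(f_\ba(\bx))K\Big(\frac{f_\ba(\bx)}H\Big),\\
\cN^\flat(\ba)&=\sum_{\bx\in\Xi}w(\bx)\int_0^1\rho(\theta)e(\theta f_\ba(\bx))\dd\theta.
\end{align*}

We first evaluate $\cN^\sharp$. Since $A^{n/2}\ge X^{5/4}$, Lemma \ref{good} shows that $\Xi$ omits $O(X^{n+3/4})$ points of $\cP^{n+1}\cap X\cD$. Restoring them costs $O(\cM Q^2ZX^{-1/4+\eps})$. On a cell $C=I_0\times\dots\times I_n$ with $I_j\in\cI$, equation \eqref{exact} gives
\[\sum_{\bx\in C}w(\bx)\mathfrak c_q(f_\ba(\bx))=\vol(C)s_q(\ba),\qquad\sum_{\bx\in C}w(\bx)=\vol(C).\]
The function $K(f_\ba(\bx)/H)$ varies by $O(Z/R)$ on $C$, and the cells that meet the boundary of $X\cD$ have total volume $O(X^{n+1}/R)$. Thus
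\begin{equation}\label{major}
\cN^\sharp(\ba)-\cM\fS(\ba)\fJ(\ba)\ll\cM Q^2\big(ZX^{-1/4+\eps}+Z^2/R\big)\ll\cM/Z.
\end{equation}

For $\cN^\flat$ we insert the majorant $\Omega(\ba/A)$ and expand the square. By \eqref{poisson},
\[\sum_{\|\ba\|\le A}|\cN^\flat(\ba)|^2\ll A^{N+\eps}\sum_{\bx,\by\in\Xi}\mu(\bx,\by).\]
Here $\mu(\bx,\by)$ is the integral of $\rho(\theta)$ over the set of $(\theta,\theta')\in(\R/\Z)^2$ for which
\begin{equation}\label{near}
\|\theta\nu(\bx)-\theta'\nu(\by)-\bk\|<1/A\quad\text{for some }\bk\in\Z^N.
\end{equation}
If $\bb\in\Lambda_{\nu(\bx)}\cap\Lambda_{\nu(\by)}$ has norm at most $A$, then \eqref{near} gives $|\langle\bk,\bb\rangle|<1$, and so $\langle\bk,\bb\rangle=0$. By Lemma \ref{good}, $\bk$ lies in the real span of $\nu(\bx)$ and $\nu(\by)$.

When $\bx=\by$, it follows that $\bk\in\Z\nu(\bx)$ and $\mu(\bx,\bx)\ll1/(AX^d)$. These terms sum to $O(\cM)$, which is $O(\cM^2/Z)$.

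Now let $\bx\ne\by$, and let $g$ and $\tau$ be as in Lemma \ref{pairs}. The points $(\alpha,\alpha')\in(\R/\Z)^2$ with $\alpha\nu(\bx)-\alpha'\nu(\by)\in\Z^N$ form a group of order $g$. So \eqref{near} confines $(\theta,\theta')$ to $g$ ellipses centred at these points. Their total area is
\[\frac{\pi g}{A^2\|\nu(\bx)\wedge\nu(\by)\|}\ll\frac{\tau}{A^2X^{2d}},\]
and on each of them
\[|\theta-\alpha|\le\frac{\|\nu(\by)\|}{A\|\nu(\bx)\wedge\nu(\by)\|}\ll\frac\tau{AX^d}.\]
The denominator of $\alpha$ divides $g$. So if $g\le Q$, then $\rho(\theta)\ll\tau/Z$ on the ellipses. If $g>Q$, then $\tau\gg Q$. Summing over dyadic ranges $\tau\asymp t$ with the help of Lemma \ref{pairs}, and using $n\ge3$, we find that
\[\sum_{\bx\ne\by}\mu(\bx,\by)\ll\cM^2\sum_tt^{2-n}\Big(\one_{t\gg Q}+\frac tZ\Big)\ll\cM^2\Big(Q^{2-n}+\frac{\log X}Z\Big).\]
Together with \eqref{major}, this proves the lemma.
\end{proof}

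\subsection{The non-Archimedean factor}
\begin{lemma}\label{nonarch}
For all but $O(A^N/L)$ locally soluble $\ba$ with $\|\ba\|\le A$, we have $\fS(\ba)\ge\frac12z^{-(n-2)/5}$.
\end{lemma}
\begin{proof}
By Lemma \ref{series} it is enough to verify its hypotheses on the $\sigma_p$, with $\gamma=n-2$. Let $\Delta(\ba)$ be the resultant of the partial derivatives of $f_\ba$. Outside a set of size $O(A^N/L)$, we have the following.
\begin{enumerate}
\item[(i)] $\Delta(\ba)\ne0$.
\item[(ii)] $|s_q(\ba)|\le Lq^{-2/5}$ for all $q\le Q^2$.
\item[(iii)] There is no squarefull $m\in(L^2,L^2z^2]$ for which $f_\ba$ and $\nabla f_\ba$ have a common zero $\br\in((\Z/m\Z)^\times)^{n+1}$.
\end{enumerate}
Indeed, (i) fails $O(A^{N-1})$ times, and \eqref{orth} shows that (ii) fails $\ll A^NL^{-2}\sum_qq^{-6/5+\eps}$ times. In (iii) we may scale $\br$ so that $r_0=1$, which leaves at most $m^n$ choices. For each of them, the congruences determine the coefficients of $t_0^{d-1}t_i$, for $0\le i\le n$, modulo $m$ in terms of the others. So each $m$ excludes $O(A^N/m)$ vectors, and the sum of $1/m$ over squarefull $m>L^2$ is $O(1/L)$.

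Fix a locally soluble $\ba$ satisfying (i)--(iii). Call a prime power $p^k\le Q$ \emph{irregular} if $|s_{p^k}(\ba)|>p^{-k/5}$, and let $r$ be the least common multiple of the irregular prime powers. If $q\le Q^2$ is a product of coprime irregular prime powers, then (ii) gives $q^{-1/5}\le Lq^{-2/5}$, so that $q\le L^5\le Q$. Multiplying in the prime power factors of $r$ one at a time, we deduce that $r\le L^5$. By the definition of $r$, we have $\sigma_p\ll p^{v_p(r)}$ for all $p\le z$, and
\begin{equation}\label{half}
|\sigma_p-1|\le\sum_{k\ge1}p^{-k/5}\le\frac12\qquad(p\nmid r,\ p>3^5).
\end{equation}

Let $p\le z$, and let $k$ be maximal with $p^k\le Q$. Then
\begin{equation}\label{sigmacount}
\sigma_p=\frac{p^k}{\varphi(p^k)^{n+1}}\#\left\{\br\in((\Z/p^k\Z)^\times)^{n+1}:f_\ba(\br)\equiv0\right\}.
\end{equation}
If $p\nmid\Delta(\ba)$, the hypersurface is smooth modulo $p$, and by Hensel's lemma we may replace $k$ by $1$. Deligne's theorem \cite[Th\'eor\`eme 8.1]{De} says that it has $\#\PP^{n-1}(\F_p)+O(p^{(n-1)/2})$ points over $\F_p$. As $n\ge3$, this is $p^{n-1}+O(p^{n-2})$. The hypersurface is irreducible, so $O(p^{n-2})$ of its points have a zero coordinate. Thus
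\begin{equation}\label{deligne}
\sigma_p=1+O(1/p)\qquad(p\nmid\Delta(\ba)).
\end{equation}

For each $p\le z$ choose a zero $\bx\in(\Z_p^\times)^{n+1}$ of $f_\ba$. Let $e_p$ be the least valuation of a partial derivative at $\bx$, which is finite by (i), and suppose that it is attained by $\partial_0f_\ba$. By Hensel's lemma, any $y_1,\dots,y_n$ with $y_i\equiv x_i\pmod{p^{2e_p+1}}$ extend to a zero in $(\Z_p^\times)^{n+1}$. So \eqref{sigmacount} gives
\begin{equation}\label{hensel}
\sigma_p\ge p^{-(2e_p+1)n}.
\end{equation}
Let $m_0$ be the product of $p^{e_p}$ over the $p\le z$ with $e_p\ge2$. Then $m_0\le L^2$, since otherwise $m_0$ would have a squarefull divisor in $(L^2,L^2z^2]$, contrary to (iii).

We use \eqref{hensel} when $p\mid r$ or $p\le3^5$, and \eqref{half} and \eqref{deligne} for the other primes. The number of prime factors of $r\Delta(\ba)$ is $o(\log A)$, so
\[\prod_{p\le z}\max\{\sigma_p,\sigma_p^{-1}\}\ll A^\eps r(r^3m_0^2)^n\le A^\eps L^{21n}.\]
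This is at most $z^{(n-2)/5}$ for large $A$, because $21n/1000<n/15\le(n-2)/5$.
\end{proof}

\subsection{The Archimedean factor}
\begin{lemma}\label{arch}
For all but $O(A^N/L)$ locally soluble $\ba$ with $\|\ba\|\le A$, we have $\fJ(\ba)\gg L^{-n}$.
\end{lemma}
\begin{proof}
Let $m_-(\ba)$ and $m_+(\ba)$ be the minimum and maximum of $f_\ba$ on the simplex $\{\bt:t_i\ge0,\ \sum t_i=1/2\}$. Adding $(t_0+\dots+t_n)^d$ to $f_\ba$ increases both by $2^{-d}$. So each line in this direction contains $O(A/L)$ integer vectors with $|m_-|\le A/L$ or $|m_+|\le A/L$. The vectors with $\|\ba\|\le A$ lie on $O(A^{N-1})$ such lines, so we may discard all these vectors.

Local solubility gives $m_-\le0\le m_+$. Hence there are now points $\bt_\pm$ of the simplex with $\pm f_\ba(\bt_\pm)>A/L$. We have $\|\nabla f_\ba\|\ll A$ on $[0,1]^{n+1}$. So if $\kappa>0$ is a small constant and $\bv\in(0,\kappa/L]^{n+1}$, then the segment from $\bt_-+\bv$ to $\bt_++\bv$ lies in $\cD$, and on it $f_\ba$ takes every value in $[-A/(2L),A/(2L)]$. As $Z\ge L$, the segment has a piece of length $\gg1/Z$ on which $|f_\ba|\le A/(2Z)$. There $K(Zf_\ba/A)\ge4/\pi^2$. These segments are parallel, and they project to a set of measure $\gg L^{-n}$ in the perpendicular hyperplane. Since $K\ge0$, Fubini's theorem completes the proof.
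\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Outside the exceptional sets of Lemmas \ref{nonarch} and \ref{arch} we have $\fS(\ba)\fJ(\ba)\gg z^{-(n-2)/5}L^{-n}\ge z^{-(n-2)/4}$. By Lemma \ref{variance}, the number of such $\ba$ with $\cN(\ba)=0$ is
\[\ll A^{N+\eps}z^{(n-2)/2}Q^{2-n}\ll A^N/L.\qedhere\]
\end{proof}

\section{Conics}\label{secconic}
In this section we prove Theorem \ref{conics}. For a $2\times3$ matrix $M$ with columns $\bc_0,\bc_1,\bc_2$, let
\[\bx(M)=(\bc_1\wedge\bc_2,\ \bc_2\wedge\bc_0,\ \bc_0\wedge\bc_1).\]
This is the cross product of the rows, so $M\bx(M)=\mathbf 0$. Let $\cC\subset\R^6$ be the set of $M$ for which all three minors are positive. Let $\cS(q)$ be the set of $M$ modulo $q$ for which all three are units. Choosing $\bc_1,\bc_2,\bc_0$ in turn shows that
\begin{equation}\label{Sq}
\#\cS(q)=\varphi_2(q)\,q\,\varphi(q)^3,\qquad\text{where }\varphi_2(q)=q^2\prod_{p\mid q}(1-p^{-2}).
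\end{equation}

We record three elementary facts. First, let $\cK\subset[-Y,Y]^2$ be convex, and fix one of the $\varphi_2(q)$ classes $\bc$ modulo $q$ with $\gcd(q,\bc)=1$. By M\"obius inversion, the number of primitive vectors of $\cK$ in this class is
\begin{equation}\label{primitive}
\frac{\vol(\cK)}{\zeta(2)\varphi_2(q)}+O(Y\log Y).
\end{equation}

Second, let $\cK\subset[-Y,Y]^6$ be convex, and take a grid of cubes of side $s\in[1,Y]$. A cube that meets both $\cK\cap\cC$ and its complement either meets the boundary of $\cK$, or lies in a region where one of the minors is $O(sY)$. So the total volume of such cubes is
\begin{equation}\label{boundary}
O(sY^{5+\eps}).
\end{equation}

Third, let a rectangle $\mathcal R$ be cut into cells $C$ by dividing each side into $\asymp R$ pieces of comparable length. Let $\mu$ be a nonnegative measure with $\mu(C)=\varrho\vol(C)+E_C$. Approximating a convex set $\Pi\subset\mathcal R$ by cells from inside and outside gives
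\begin{equation}\label{cells}
\mu(\Pi)=\varrho\vol(\Pi)+O\Big(\frac{\varrho\vol(\mathcal R)}R+\sum_C|E_C|\Big).
\end{equation}

\subsection{Matrices with prime minors}
\begin{lemma}\label{minors}
There is $c_4>0$ with the following property. For each large integer $Y$ there is $W:\Z^6\to[0,\infty)$, supported on the $M$ with $\bx(M)\in\cP^3$ and satisfying $W\ll Y^\eps$, such that
\[\sum_{\substack{M\in\cK\\M\equiv M_0\ (\mathrm{mod}\ q)}}W(M)=\frac{\one_{\cS(q)}(M_0)}{\#\cS(q)}\vol(\cK\cap\cC)+O(Y^{6-c_4})\]
for all $q\le Y^{c_4}$, all $M_0$ and all convex $\cK\subset[-Y,Y]^6$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{weight} with $X=2Y^2$. Put $c_4=c_0/4$ and
\[W(M)=\zeta(2)w(x_0)w(x_1)w(x_2),\qquad\text{where }\bx=\bx(M).\]
If $M_0\notin\cS(q)$ the sum vanishes, because $w$ is supported on primes exceeding $q$. So let $M_0\in\cS(q)$, and write $\bx(M_0)\equiv(r_0,r_1,r_2)$. It suffices to prove the formula with error $O(Y^{6+\eps}/R)$ when $\cK$ is a box contained in $\cC$. Indeed, by \eqref{boundary}, a grid of side $\lfloor YR^{-1/7}\rfloor$ then gives the general case with error $O(Y^{6+\eps}R^{-1/7})$.

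Let $\cK=\cB_0\times\cB_1\times\cB_2$ be such a box. From now on each $\bc_i$ is restricted to $\cB_i$ and to the class modulo $q$ prescribed by $M_0$. By the divisor bound, $\bc_1\wedge\bc_2$ takes each positive value $O(X^{1+\eps})$ times.

\medskip
\emph{The sum over $\bc_0$.} We claim that
\begin{equation}\label{step1}
\sum W(M)=\frac{\zeta(2)\vol(\cB_0)}{\varphi(q)^2}\sum_{\bc_1,\bc_2}w(\bc_1\wedge\bc_2)+O(X^{3+\eps}/R).
\end{equation}
The terms with $\bc_1\wedge\bc_2\le X^{0.9}$ contribute $O(X^{2.9+\eps})$ to each side. Fix $\bc_1,\bc_2$ for which $p=\bc_1\wedge\bc_2$ is a prime in $(X^{0.9},X]$. Since $p>Y$, neither vector vanishes modulo $p$, and so $\bc_2\equiv-\lambda\bc_1\pmod p$ for some unit $\lambda$.

The map $\bc_0\mapsto(x_1,x_2)$ has determinant $\pm p$, and $p\bc_0+x_1\bc_1+x_2\bc_2=\mathbf0$. It therefore takes $\Z^2$ onto the lattice $x_1\equiv\lambda x_2\pmod p$. It takes the class of $\bc_0$ to the points of this lattice with $x_i\equiv r_i\pmod q$, and it takes $\cB_0$ to a parallelogram in $(0,X]^2$ of area $p\vol(\cB_0)$.

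For $I_1,I_2\in\cI$ put
\[E(p,\lambda)=\sum_{\substack{x_i\in I_i,\ x_i\equiv r_i\ (\mathrm{mod}\ q)\\x_1\equiv\lambda x_2\ (\mathrm{mod}\ p)}}w(x_1)w(x_2)-\frac{|I_1||I_2|}{p\varphi(q)^2},\]
and let $S_i(\chi)$ be the sum of $w(x)\chi(x)$ over $x\in I_i$ with $x\equiv r_i\pmod q$. We detect the congruence modulo $p$ by characters, and evaluate the principal term by \eqref{exact}. This gives
\[E(p,\lambda)=\frac1{p-1}\sum_{\chi\ne\chi_0\ (\mathrm{mod}\ p)}\overline\chi(\lambda)S_1(\chi)\overline{S_2(\chi)}+O(X^{0.2+\eps}).\]
The error accounts for the terms with $x_i=p$ and for the difference between $1/p$ and $1/(p-1)$. Now $S_1(\chi)S_2(\chi)$ is a character sum of length $X^2$, whose coefficients are $O(X^\eps)$ and do not depend on $p$. The large sieve gives
\[\sum_{p\le X}\ \sum_{\chi\ne\chi_0\ (\mathrm{mod}\ p)}|S_1(\chi)S_2(\chi)|^2\ll X^{4+\eps}.\]
By Parseval's identity in $\lambda$ we obtain $\sum_{p,\lambda}|E(p,\lambda)|^2\ll X^{3.1+\eps}$, where $X^{0.9}<p\le X$. Cauchy's inequality then gives $\sum_{p,\lambda}|E(p,\lambda)|\ll X^{2.55+\eps}$.

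The rows of the matrix $(\bc_1\ \bc_2)$ are independent vectors of norm $O(Y)$ in the lattice $\{(s,t):t\equiv-\lambda s\pmod p\}$. By \eqref{latticecount}, each $(p,\lambda)$ thus arises from $O(Y^4/p^2)=O(X^{0.2})$ pairs $\bc_1,\bc_2$. We apply \eqref{cells} with $\varrho=1/(p\varphi(q)^2)$, multiply by $\zeta(2)w(p)$, and sum over $\bc_1,\bc_2$. The total error is
\[\ll X^{1+\eps}\sum_{p\le X}\frac{X^2}{pR}+R^2X^{2.75+\eps}\ll\frac{X^{3+\eps}}R,\]
which proves \eqref{step1}.

\medskip
\emph{The sum over $\bc_2$.} If $\bc_1$ is not primitive and $\bc_1\wedge\bc_2$ is prime, then this prime is at most $Y$. So at a cost of $O(Y^{3+\eps})$ in the sum on the right of \eqref{step1}, we may assume that $\bc_1=(a,b)$ is primitive and $a\ne0$.

Choose $\bc'=(a',b')\in\Z^2$ with $\bc_1\wedge\bc'=1$, and write $\bc_2=m\bc'+t\bc_1$. Then $m=\bc_1\wedge\bc_2$, and the first coordinate of $\bc_2$ is $y=ma'+ta$. The map $\bc_2\mapsto(m,y)$ takes $\cB_2$ to a parallelogram in $(0,X]\times[-Y,Y]$ of area $|a|\vol(\cB_2)$. For some integer $t_0$, it takes the class of $\bc_2$ to the set of integer pairs with
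\begin{equation}\label{congs}
m\equiv r_0\pmod q,\qquad y\equiv ma'+t_0a\pmod{aq}.
\end{equation}

Divide $(-Y-1,Y]$ into intervals $J=(u,v]$ with integer endpoints and length $\asymp Y/R$. For $I\in\cI$ let
\[S_I(\theta)=\sum_{k:\ r_0+qk\in I}w(r_0+qk)e(k\theta).\]
We detect the second congruence in \eqref{congs} by additive characters, and use \eqref{exact} for the trivial one. The sum of $w(m)$ over the solutions in $I\times J$ is then
\[\frac{|I||J|}{|a|q\varphi(q)}+O\Big(\sum_{1\le h\le|a|q}\frac{|S_I(ha'/a)|}h\Big).\]
Each class of $k$ modulo $a$ has weight $O(X^{1+\eps}/|a|)$ in $S_I$. Parseval's identity therefore gives $\sum_{j\bmod a}|S_I(j/a)|^2\ll X^{2+\eps}$, and hence $\sum_{j\bmod a}|S_I(j/a)|\ll|a|^{1/2}X^{1+\eps}$. Since $a'b\equiv-1\pmod a$, the number $ha'$ falls in any given class modulo $a$ for $O(\gcd(h,a)Y/|a|)$ values of $b$. Summed over $a$ and $b$, the error for one cell is thus
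\[\ll\sum_{0<|a|\le Y}\sum_{1\le h\le|a|q}\frac{\gcd(h,a)}h\cdot\frac{YX^{1+\eps}}{|a|^{1/2}}\ll Y^{7/2+\eps}.\]
We now apply \eqref{cells} with $\varrho=1/(|a|q\varphi(q))$, and count the vectors $\bc_1$ by \eqref{primitive}. The result is
\[\sum_{\bc_1,\bc_2}w(\bc_1\wedge\bc_2)=\frac{\vol(\cB_1)\vol(\cB_2)}{\zeta(2)\varphi_2(q)q\varphi(q)}+O\Big(\frac{Y^{4+\eps}}R+R^2Y^{7/2+\eps}\Big).\]
The second error term is smaller than the first. Inserting this in \eqref{step1} and recalling \eqref{Sq} completes the proof.
\end{proof}

\subsection{Random pencils}
A \emph{pencil} is a pair $\bM=(M_1,M_2)\in\Z^{12}$ of $2\times3$ matrices. We write $M(\bu)=u_1M_1+u_2M_2$, so that the coordinates of $\bx(M(\bu))$ are binary quadratic forms in $\bu$. The pencil is \emph{admissible} if $M(\bu)\in\cC$ for some $\bu\in\R^2$ and, for each $p$, $M(\bu)\in\cS(p)$ for some $\bu\in\F_p^2$.

\begin{lemma}\label{pencils}
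For each $\eta>0$ there is $\delta_1>0$ with the following property. For all but $O(T^{12-\delta_1})$ admissible pencils in $[-T,T]^{12}$, there is $\bu\in\Z^2\cap[-T^\eta,T^\eta]^2$ with $\bx(M(\bu))\in\cP^3$.
\end{lemma}
\begin{proof}
We may assume that $\eta\le c_4/20$. Put $U=T^\eta$, $Q=U^{1/5}$, $z=Q^{1/5}$ and $Y=\lceil2UT\rceil$, and let $W$ be given by Lemma \ref{minors}. Let $\cU$ be the set of primitive vectors in $(0,U]\times[-U,U]$.

Define $g_p=p^6\one_{\cS(p)}/\#\cS(p)-1$. By \eqref{Sq}, this function is $O(1)$, has mean zero and has mean square $O(1/p)$. Let $g_q=\prod_{p\mid q}g_p$ for squarefree $q$, and $g_q=0$ otherwise. Then $g_q\ll q^\eps$, the $g_q$ are orthogonal, and $\sum_{q\mid k}g_q=k^6\one_{\cS(k)}/\#\cS(k)$. Put
\[F=W-\one_\cC\sum_{q\le Q}g_q,\]
so that $F\ll QT^\eps$.

\medskip
\emph{The variance.} We will show that
\begin{equation}\label{pencilvar}
\sum_{\bM\in[-T,T]^{12}}\Big(\sum_{\bu\in\cU}F(M(\bu))\Big)^2\ll T^{12+\eps}U^4/Q.
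\end{equation}
Let $k\le2U^2$. The mean of $g_q$ over the class $M_0$ modulo $k$ is $\one_{q\mid k}g_q(M_0)$. We sum $g_q$ over cubes of side $kq$, using \eqref{boundary}, and we sum $W$ by Lemma \ref{minors}. For convex $\cK\subset[-Y,Y]^6$ this gives
\begin{equation}\label{Fsum}
\sum_{\substack{M\in\cK\\M\equiv M_0\ (\mathrm{mod}\ k)}}F(M)=\frac{G_k(M_0)}{k^6}\vol(\cK\cap\cC)+O(Y^{6-c_4}),\qquad G_k=\sum_{q\mid k,\ q>Q}g_q.
\end{equation}
The function $G_k$ is $O(T^\eps)$ and has mean square $O(T^\eps/Q)$. It is unchanged when $M_0$ is multiplied by a unit modulo $k$.

Let $\bu\ne\bv$ lie in $\cU$, and put $k=|\bu\wedge\bv|\in[1,2U^2]$. There is a basis $\bu,\bu'$ of $\Z^2$ with $\bv=\lambda\bu+k\bu'$ and $\gcd(\lambda,k)=1$. Hence $\bM\mapsto(M(\bu),M(\bv))$ maps $\Z^{12}$ bijectively to the set of integral pairs $(M,M')$ with $M'\equiv\lambda M\pmod k$. It maps $[-T,T]^{12}$ to a convex set $\cK^*\subset[-Y,Y]^{12}$ of volume $k^6(2T)^{12}$.

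For each $M$ we sum over $M'$ by \eqref{Fsum}, and write the resulting volume as an integral over real $M'$. For each real $M'$ and each class $M_0$ modulo $k$, we then sum over $M$ by \eqref{Fsum}. Both steps are permitted because the slices of $\cK^*$ are convex. We obtain
\[\sum_\bM F(M(\bu))F(M(\bv))=\frac{\vol(\cK^*\cap(\cC\times\cC))}{k^{12}}\sum_{M_0\bmod k}G_k(M_0)^2+O(QY^{12-c_4+\eps}).\]
Both terms are $O(T^{12+\eps}/Q)$. The terms with $\bu=\bv$ contribute $O(T^{12+\eps}U^2Q^2)$ in total, and \eqref{pencilvar} follows.

\medskip
\emph{The local factors.} The set of $\bu\in(0,U]\times[-U,U]$ with $M(\bu)\in\cC$ is a disjoint union of $O(1)$ convex sets. Write its area as $U^2\fJ(\bM)$. By \eqref{primitive},
\begin{equation}\label{pencilmain}
\sum_{\bu\in\cU}(W-F)(M(\bu))=\frac{U^2}{\zeta(2)}\fS(\bM)\fJ(\bM)+O(Q^3UT^\eps).
\end{equation}
Here $\fS$ is as in \eqref{Sdef}, with $s_q(\bM)$ now the mean of $g_q(M(\bu))$ over the classes $\bu$ modulo $q$ with $\gcd(q,\bu)=1$.

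This $s_q$ is multiplicative in $q$ and is supported on squarefree $q$. For uniformly random $\bM$ modulo $p$, the variables $g_p(M(\bu))$ with $\bu\in\PP^1(\F_p)$ are pairwise independent. So $s_p$ has mean zero and mean square $O(p^{-2})$, and the family has type $1$. Moreover
\[\sigma_p=1+s_p=\frac{p^6}{\#\cS(p)}\cdot\frac{\#\{\bu\in\PP^1(\F_p):M(\bu)\in\cS(p)\}}{p+1}.\]
If $\bM$ is admissible, none of its three quadratic forms vanishes identically modulo $p$, and the number of $\bu$ counted here is at least $\max\{1,p-5\}$. The product in \eqref{tame} is therefore $(\log z)^{O(1)}$. By Lemma \ref{series}, $\fS(\bM)\ge\frac12z^{-1/5}$ for all but $O(T^{12}z^{-1/3})$ admissible pencils.

Let $\Phi(\bu)$ be the product of the three quadratic forms. Its discriminant $\Delta(\bM)$ is a form of degree $60$ in $\bM$. To see that $\Delta$ is not identically zero, note that
\[M(\bu)=\begin{pmatrix}u_1&u_2&0\\0&u_1&u_2\end{pmatrix}\quad\text{gives}\quad\bx(M(\bu))=(u_2^2,-u_1u_2,u_1^2).\]
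Multiplying on the right by elements of $\mathrm{SL}_3(\R)$, we obtain any three independent quadratic forms, up to scaling.

Fix a primitive integer vector at which $\Delta\ne0$. On each line in this direction, $\Delta$ is a polynomial of degree $60$ with fixed leading coefficient. So $|\Delta|\le T^{60}/z$ at only $O(Tz^{-1/60})$ integer points of the line. We may therefore assume that $|\Delta(\bM)|>T^{60}/z$, at the cost of $O(T^{12}z^{-1/60})$ pencils.

Write $\Phi=C\ell_1\cdots\ell_6$, where the $\ell_i$ are complex linear forms of norm $1$. Then $C\ll T^6$ and $|\Delta|=|C|^{10}\prod_{i<j}|\ell_i\wedge\ell_j|^2$. So any two real lines on which $\Phi$ vanishes make an angle $\gg z^{-1/2}$. For admissible $\bM$, the set $\{\bu:M(\bu)\in\cC\}$ is a nonempty union of components of $\{\Phi\ne0\}$, and it is symmetric under $\bu\mapsto-\bu$. Hence $\fJ(\bM)\gg z^{-1/2}$.

For the admissible pencils that remain, the right side of \eqref{pencilmain} is $\gg U^2z^{-7/10}$. By \eqref{pencilvar}, the number of them with $\sum_\bu W(M(\bu))=0$ is $O(T^{12+\eps}z^{7/5}/Q)$. This proves the lemma with $T^{\delta_1}=z^{1/60}$.
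\end{proof}

\subsection{From conics to pencils}
To a pencil we attach the $2\times2$ matrix $\Psi(\bt)$ with columns $M_1\bt$ and $M_2\bt$, whose entries are linear forms in $\bt=(t_0,t_1,t_2)$. Every $2\times2$ matrix of integral linear forms arises in this way. We say that the pencil \emph{represents} the ternary quadratic form $f=\det\Psi$. Since $\Psi(\bt)\bu=M(\bu)\bt$, we have
\begin{equation}\label{onconic}
f(\bx(M(\bu)))=0\qquad\text{for all }\bu.
\end{equation}
Replacing $\Psi$ by $g\Psi h$, for $2\times2$ matrices $g$ and $h$, replaces $\bx(M(\bu))$ by $\det(g)\,\bx(M(h\bu))$. In particular, if $g,h\in\mathrm{SL}_2(\Z)$, then both $f$ and admissibility are preserved.

\begin{lemma}\label{represent}
Let $L\ge1$ and $\|\ba\|\le A$. Suppose that $f=f_\ba$ is nonsingular and locally soluble, and has no nonzero integer zero of norm at most $A/L$. Then $f$ is represented by an admissible pencil with entries $O(LA^{1/2})$.
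\end{lemma}
\begin{proof}
Let $D$ be the determinant of the Hessian of $f$. By the Hasse--Minkowski theorem and weak approximation, $f$ has a primitive zero $\by$ whose coordinates are positive and coprime to $2D$. Take a basis $\ell_1,\ell_2$ of $\Lambda_\by$ as the rows of $M_1$, ordered so that $\bx(M_1)=\by$. Extend it to a basis $\ell_0,\ell_1,\ell_2$ of the integral linear forms. In this basis $f$ has no term in $\ell_0^2$, so $f=\ell_1\ell_4-\ell_2\ell_3$ for some integral linear forms $\ell_3,\ell_4$. Taking these as the rows of $M_2$ gives a pencil that represents $f$.

Over any field in which $f$ is nonsingular, $M(\bu)$ has rank $2$ for all $\bu\ne\mathbf0$. For otherwise $\bv^T\Psi(\bt)\bu$ would vanish identically for some $\bv\ne\mathbf0$, and $f$ would be a product of linear forms.

The conditions for admissibility at the real place and at $p\mid2D$ are met by $\bu=(1,0)$. If $p\nmid2D$, take a zero $\bt\in(\F_p^\times)^3$ of $f$, and $\bu\ne\mathbf0$ with $\Psi(\bt)\bu=\mathbf0$. Then $\bt$ spans the kernel of $M(\bu)$, so $\bx(M(\bu))$ is a nonzero multiple of $\bt$. Thus the pencil is admissible.

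It remains to reduce it. By the spectral theorem, $f=\pm(l_1^2+l_2^2-l_3^2)$ for real linear forms $l_i$ with coefficients $O(A^{1/2})$. So $f=\det\Psi'$, where $\Psi'$ is
\[\begin{pmatrix}l_1&l_2+l_3\\l_3-l_2&l_1\end{pmatrix},\]
with its columns exchanged if necessary. Both $\Psi$ and $\Psi'$ are isometric embeddings of $(\R^3,f)$ in the space of real $2\times2$ matrices, equipped with the determinant. By Witt's theorem they differ by an isometry of that space. By a classical theorem of Frobenius, each such isometry is $B\mapsto gBh$ or $B\mapsto gB^Th$ with $\det(gh)=1$. After transposing $\Psi'$ if necessary and rescaling $g$ and $h$, we have $\Psi=g\Psi'h$ with $\det g=\det h=\pm1$.

Let $\bu\in\Z^2$ be nonzero. Then $\bx(M(\bu))$ is a nonzero integer zero of $f$. It equals $\pm\bx(M'(h\bu))$, where $M'$ is the real pencil attached to $\Psi'$. Hence $A/L\ll A\|h\bu\|^2$. So the lattice $h\Z^2$ has determinant $1$ and minimum $\gg L^{-1/2}$, and therefore has a basis of norm $O(L^{1/2})$. In other words, $h\gamma_2$ has entries $O(L^{1/2})$ for some $\gamma_2\in\mathrm{SL}_2(\Z)$. The matrix $\Psi^T$ is also integral with determinant $f$, so the same argument gives $\gamma_1\in\mathrm{SL}_2(\Z)$ for which $\gamma_1g$ has entries $O(L^{1/2})$. The pencil attached to $\gamma_1\Psi\gamma_2=(\gamma_1g)\Psi'(h\gamma_2)$ has the required properties.
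\end{proof}

\begin{proof}[Proof of Theorem \ref{conics}]
We may assume that $\eta\le1$. Let $\delta_1$ be given by Lemma \ref{pencils} with $\eta/4$ in place of $\eta$. Put $\delta=\min\{\delta_1/26,\eta/10\}$ and $L=A^\delta$. We discard the $O(A^5)$ singular forms. We also discard the forms with a nonzero integer zero of norm at most $A/L$; by Lemma \ref{smallzeros} there are $O(A^{6-\delta})$ of these.

By Lemma \ref{represent}, each remaining locally soluble form is represented by an admissible pencil in $[-T,T]^{12}$, where $T\asymp A^{1/2+\delta}$. A pencil represents only one form. So the exceptional pencils of Lemma \ref{pencils} account for
\[\ll T^{12-\delta_1}\ll A^{6+12\delta-\delta_1/2}\le A^{6-\delta}\]
forms. By \eqref{onconic}, every other form has a zero in $\cP^3$ of norm $\ll T^{2+\eta/2}\ll A^{1+\eta/2}$. Its coordinates are not all equal, because the forms vanishing at $(1,1,1)$ have been discarded.
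\end{proof}

\end{document}
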